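\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Hess}{\mathrm{Hess}}

\theoremstyle{plain}
\newtheorem*{main}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title{Barycentric straightening away from flats}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Barycenter method, bounded cohomology, simplicial volume, non-positive curvature.}
\subjclass[2020]{53C23 (primary), 20J06 (secondary)}

\begin{abstract}
We show that, on a closed manifold of non-positive curvature, flats are the only obstruction to boundedness of cohomology classes of degree at least two. More precisely, any such class has a bounded representative if it vanishes near a closed set swept out by infinite flat sectors. As a consequence, if the simplicial volume is zero, then every point of the universal cover is the corner of a flat quadrant, and lies on a complete flat plane when the metric is real analytic. We make no assumption on the dimension, on the nullity of the curvature tensor, or on the way flats intersect. An example shows that complete planes cannot be expected for smooth metrics.
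\end{abstract}

\maketitle

\section{Introduction}

On a closed negatively curved manifold, all real cohomology classes of degree at least two are bounded, and the simplicial volume is positive \cite{Gr}. Both statements fail in non-positive curvature, as one sees from flat tori and graph manifolds. The problem is then to identify the geometry responsible for the failure. In infinitesimal form, this is the subject of a conjecture of Gromov: if the simplicial volume vanishes, the Ricci tensor should degenerate somewhere, and according to Connell and Wang, everywhere \cite[Conjecture 4.1]{CW2}. Here we consider the large-scale form. Does vanishing of the simplicial volume force actual flats, of infinite size, through every point? More generally, is a class bounded as soon as it can be supported away from the flats? We answer both questions affirmatively.

Let $M$ be a closed, connected, oriented Riemannian manifold of non-positive curvature and dimension $n\geq 2$, with universal cover $X$. A \emph{flat sector} is an isometrically embedded copy in $X$ of a closed, infinite, planar sector of angle in $(0,\pi]$. A \emph{balanced fan} at $x$ is a finite collection of flat sectors with vertex $x$ and one edge in common, such that the initial directions of all the edges contain $0\in T_xX$ in their convex hull. A flat half-plane is the simplest example. The \emph{flat locus} $F\subseteq M$ is the image of the set of vertices of balanced fans.

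\begin{main}
Every class in $H^k(M,\mathbb R)$, $k\geq 2$, which restricts to zero on a neighborhood of the flat locus $F$ has a bounded representative. In particular:
\begin{enumerate}
\item The comparison map $H_b^k(M,\mathbb R)\to H^k(M,\mathbb R)$ is surjective for all $k>\max\{1,\dim F\}$, where $\dim$ is the covering dimension.
\item If the simplicial volume $\|M\|$ vanishes, then $F=M$. Every point of $X$ is then the corner of a flat quadrant, and lies on a complete flat plane if the metric is real analytic.
\end{enumerate}
\end{main}

Our starting point is the barycentric straightening of Lafont and Schmidt \cite{LS}, as used in lower degrees by Lafont and Wang \cite{LW} (building on \cite{BCG} and \cite{CF}). The principle behind their estimate is that the Hessian of the barycenter functional can only degenerate when the directions defining it degenerate as well, so that the two effects compensate. We use a large-scale version of this principle. Away from $F$, and outside a set of bounded volume, an approximate barycenter sees two of the vertices in almost opposite directions (Section \ref{sec:Jacobian}). This leaves long tubes around the edges, which need not become thin, since we have no negative curvature at our disposal. We handle them by perturbing the vector fields that define the barycenter (Section \ref{sec:counting}). The {\bf Main Theorem} follows in Section \ref{sec:bounded}.

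\begin{remark}
The set $F$ is empty exactly when $\pi_1(M)$ is hyperbolic, and this case is due to Mineyev \cite{Mi}. Relatively hyperbolic groups were treated in \cite{MY} and \cite{Fra}. Without any hyperbolicity assumption on the group, the closest results are the following two. Connell and Wang \cite{CW2}, who introduced the idea of localizing the straightening at one point, proved that $\|M\|>0$ if no ray issuing from some point carries a perpendicular parallel Jacobi field. Connell, Ruan and Wang \cite{CRW} proved that $\|M\|>0$ if $M$ contains an isolated, closed, totally geodesic hypersurface. Both are special cases of part (2). This is immediate for the first, and is checked for the second in Section \ref{subsec:hypersurface}.

We do not prove Gromov's conjecture in full: part (2) reduces it to manifolds with $F=M$. The conjecture is known in dimension four (Kim and Wan \cite{KW}), and when the $(\lfloor n/4\rfloor+1)$-Ricci curvature is negative at a point (\cite{CW1}, \cite{CW2}). These results neither imply ours nor follow from it.
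\end{remark}

\section{Preliminaries}

\subsection{Manifolds of non-positive curvature}
Our general references are \cite{Ba} and \cite{BH}. We write $\Gamma=\pi_1(M)$, and denote by $\widetilde A\subseteq X$ the preimage of a subset $A\subseteq M$. The geodesic segment from $x$ to $y$ is $[x,y]$, and balls $B(x,r)$ are closed. Since $\Gamma$ is cocompact, balls of a given radius have uniformly bounded volume. The distance to a closed convex set is a convex function. The unit vector at $x$ pointing to $y\in X\cup\partial X$, $y\neq x$, depends continuously on $(x,y)$. Comparison with the Euclidean plane gives
\begin{equation}\label{eqn:angle}
\angle_x(y,y')\leq \arcsin\frac{d(y,y')}{d(x,y)}\qquad\text{whenever } d(y,y')<d(x,y).
\end{equation}
We will need two further standard facts.

\begin{prop}\label{prop:sector}
Let $c$ be a geodesic ray and $\xi\in\partial X$. Suppose that $\angle_{c(t)}(c(\infty),\xi)$ is a constant in $(0,\pi)$. Then $c$ and the ray from $c(0)$ to $\xi$ are the edges of a flat sector. If $c$ is a line and the angle is constant on all of $\mathbb R$, then $c$ bounds a flat half-plane.
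\end{prop}

The first statement is \cite[II.9.8(2) and II.9.9]{BH}. For the second, take the increasing union of the sectors at $c(t)$ as $t\to-\infty$.

\begin{prop}\cite[Lemma III.3.1]{Ba}\label{prop:Ballmann}
If a line $\ell$ bounds no flat strip of width $R$, then its endpoints have neighborhoods in $X\cup\partial X$ such that every geodesic from one to the other passes within $R$ of $\ell(0)$.
\end{prop}

By the Arzel\`a--Ascoli theorem, such an $R$ exists whenever $\ell$ bounds no flat half-plane.

\subsection{The flat locus}
We call the common edge of a fan its \emph{binding}.

\begin{lem}\label{lem:locus}
The set $\widetilde F$ is closed and contains every flat half-plane. Each balanced fan has a sector of angle at least $\pi/2$. If the metric is real analytic, then $\widetilde F$ is the union of the complete flat planes.
\end{lem}

\begin{proof}
By Carath\'eodory's theorem, any balanced fan contains one with at most $n+1$ sectors. Given a sequence of these with converging vertices, we can pass to a subsequence so that the bindings and the sectors converge. Sectors whose angles tend to zero collapse onto the binding, and we discard them. The origin remains in the convex hull of the edge directions, so at least one sector survives, and the limit is a balanced fan. Thus $\widetilde F$ is closed. Each point of a half-plane is on the boundary of a half-plane, so it belongs to $\widetilde F$.

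If all angles in a fan were acute, every edge direction would have positive inner product with that of the binding, and the fan could not be balanced. Finally, in the analytic case, the exponential image of the tangent plane to a flat sector is an analytic surface. Its curvature and second fundamental form vanish on an open set, hence everywhere.
\end{proof}

\subsection{Barycenter method}\label{subsec:barycenter}
We define barycenters by means of distance functions, as in Kleiner \cite{Kl}. For $z\in X$, put
$$f_z(x)=\sqrt{1+d(x,z)^2}.$$
This function is smooth and strictly convex, and $|\nabla f_z|<1$. Its Hessian is bounded independently of $z$, because the curvature of $X$ is bounded below. For a tuple $Z=(z_0,\ldots,z_k)$ and a point $a$ of the standard simplex $\Delta^k$, let
$$m_Z(x,a)=\sum_{i=0}^k a_i\nabla f_{z_i}(x).$$
The barycentric simplex sends $a$ to the unique zero of $m_Z(\cdot,a)$. When $k=n$, its Jacobian has absolute value
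$$\frac{\left|(\nabla f_{z_1}-\nabla f_{z_0})\wedge\cdots\wedge(\nabla f_{z_n}-\nabla f_{z_0})\right|}{\det\left(\sum a_i\,\Hess f_{z_i}\right)}.$$
In our setting the denominator cannot be controlled. We will instead spread the simplex over the set of \emph{approximate barycenters}
$$\mathcal B_\delta(Z)=\{x\in X : |m_Z(x,a)|\leq 2\delta \text{ for some } a\in\Delta^k\},$$
where $0<\delta<1/4$. This set is compact, since (\ref{eqn:angle}) shows that $|m_Z(x,a)|\to 1$, uniformly in $a$, as $x\to\infty$. We also allow ourselves to perturb the gradients.

\begin{defn}
A family $(w_z)_{z\in X}$ of smooth vector fields on $X$ is \emph{$\delta$-admissible} if $w_{\gamma z}=\gamma_*w_z$ for all $\gamma\in\Gamma$, if $|w_z-\nabla f_z|\leq\delta$ everywhere, and if the covariant derivatives $\nabla w_z$ are uniformly bounded. No regularity in $z$ is required.
\end{defn}

Fix such a family. Choose a Thom form for $TM$ supported in the vectors of length at most $\delta$, that is, a closed $n$-form with integral one on each fiber \cite[\S 6]{BT}. Let $\tau$ be its lift to $TX$. We define $s_Z:X\times\Delta^k\to TX$ by $s_Z(x,a)=\sum a_iw_{z_i}(x)$, and for a $k$-form $\alpha$ on $X$ we set
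\begin{equation}\label{eqn:cochain}
I_\alpha(Z)=\int_{X\times\Delta^k}s_Z^*\tau\wedge\alpha .
\end{equation}
The integrand is supported in $\mathcal B_\delta(Z)\times\Delta^k$. The number $I_\alpha(Z)$ is our substitute for the integral of $\alpha$ over the straightened simplex, and the role of the Jacobian is played by
$$J_Z(x)=\left|(w_{z_1}-w_{z_0})\wedge\cdots\wedge(w_{z_k}-w_{z_0})\right|(x).$$

\begin{prop}\label{prop:reduction}
There is a constant $C$, independent of $Z$ and $\alpha$, such that
$$|I_\alpha(Z)|\leq C\int_{\mathcal B_\delta(Z)}J_Z(x)\,|\alpha(x)|\,dx.$$
\end{prop}

\begin{proof}
As $\alpha$ is pulled back from $X$, the only component of $s_Z^*\tau$ that contributes has degree $k$ along $\Delta^k$ and degree $n-k$ along $X$. The differential of $s_Z$ sends the edge vectors of $\Delta^k$ at its first vertex to the vertical vectors $w_{z_i}-w_{z_0}$. It sends unit vectors tangent to $X$ to vectors of uniformly bounded length in the Sasaki metric, by admissibility. Finally $\tau$ is bounded, being the lift of a compactly supported form.
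\end{proof}

\section{Jacobian Estimate}\label{sec:Jacobian}

In this section and the next, we fix a compact set $K\subseteq M\setminus F$. Constants may depend on $M$ and $K$, but never on the vertices of a simplex. Our goal is the following.

\begin{thm}\label{thm:Jacobian}
There exist $\delta\in(0,1/4)$, a $\delta$-admissible family, and a constant $C$ such that
$$\int_{\widetilde K\cap\mathcal B_\delta(Z)}J_Z(x)\,dx\leq C$$
for all $2\leq k\leq n$ and all $Z\in X^{k+1}$.
\end{thm}

We first locate the approximate barycenters, in Section \ref{subsec:locate}. In Section \ref{subsec:matching} we state a ``vertex matching'' theorem, and in Section \ref{subsec:proof-Jacobian} we combine the two.

\subsection{Locating the approximate barycenters}\label{subsec:locate}

\begin{lem}\label{lem:width}
There exist $W\geq1$ and $\epsilon\in(0,1/2)$ such that, if $x\in\widetilde K$ and $y,y'\in X$ satisfy $\angle_x(y,y')\geq\pi-3\epsilon$, then $[y,y']$ meets $B(x,W)$.
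\end{lem}

\begin{proof}
Otherwise we find $x_\nu\in\widetilde K$ and $y_\nu,y'_\nu$ for which the angle tends to $\pi$, while $d(x_\nu,[y_\nu,y'_\nu])\to\infty$. After translating by $\Gamma$ and passing to a subsequence, $x_\nu\to x\in\widetilde K$, and $y_\nu,y'_\nu$ converge to the two ends of a line through $x$. Since $x\notin\widetilde F$, this line bounds no flat half-plane. This contradicts Proposition \ref{prop:Ballmann}.
\end{proof}

The constants $W$ and $\epsilon$ are now fixed. For $z,z'\in X$, we define the set of \emph{passages}
$$P(z,z')=\{x\in\widetilde K\setminus\{z,z'\} : \angle_x(z,z')\geq\pi-\epsilon\}.$$
The next lemma says that a large-scale degeneration of the barycenter functional can only occur at passages.

\begin{lem}\label{lem:two-points}
There exist $\delta\in(0,1/4)$ and $R>0$ with the following property. Let $k\leq n$, $Z\in X^{k+1}$, and $a\in\Delta^k$. Suppose that $x,y\in\widetilde K$ are at distance at least $R$ from each other and from all the $z_i$, and that
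$$|m_Z(x,a)|\leq3\delta,\qquad |m_Z(y,a)|\leq 3\delta.$$
Then $x\in P(z_i,z_j)$ for some $i\neq j$.
\end{lem}

\begin{proof}
Take a sequence of counterexamples $Z^\nu,a^\nu,x_\nu,y_\nu$, with $\delta_\nu\to0$ and $R_\nu\to\infty$. We pass to subsequences freely. We can assume that $k$ is fixed and $a^\nu\to a$. Let $A=\{i:a_i>0\}$.

Let $c_\nu:[0,L_\nu]\to X$ be the unit speed geodesic from $x_\nu$ to $y_\nu$, and let $g_i^\nu$ be the derivative of $f_{z_i^\nu}\circ c_\nu$. Each $g_i^\nu$ is non-decreasing, and
$$\sum_i a_i^\nu\left(g_i^\nu(L_\nu)-g_i^\nu(0)\right)\leq 6\delta_\nu.$$
So for $i\in A$ the oscillation of $g_i^\nu$ tends to zero, and we can assume
\begin{equation}\label{eqn:slope}
\sup_{[0,L_\nu]}|g_i^\nu+\cos\theta_i|\longrightarrow 0
\end{equation}
for some $\theta_i\in[0,\pi]$.

Translating by $\Gamma$, we arrange that $x_\nu\to x\in\widetilde K$, that $c_\nu$ converges to a ray $c$ with initial direction $v$, and that $z_i^\nu\to\xi_i\in\partial X$. Let $u_i$ be the direction from $x$ to $\xi_i$. In the limit we obtain
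$$\sum_{i\in A}a_iu_i=0,\qquad \angle_{c(t)}(c(\infty),\xi_i)=\theta_i\quad(i\in A,\ t\geq0).$$
Suppose no $\theta_i$ equals $\pi$. For each $i\in A$, either $u_i=v$, or Proposition \ref{prop:sector} gives a flat sector with edge directions $v$ and $u_i$. The relation $\sum a_iu_i=0$ shows that the second case occurs, and that these sectors form a balanced fan at $x$. This is impossible, so $\theta_i=\pi$ for some $i\in A$.

Now repeat the previous paragraph at the points $y_\nu$, with the geodesics reversed. By (\ref{eqn:slope}), this replaces each $\theta_j$ by $\pi-\theta_j$. Hence $\theta_j=0$ for some $j\in A$. It follows that $u_i=-v$ and $u_j=v$, so $x_\nu\in P(z_i^\nu,z_j^\nu)$ for large $\nu$. This is a contradiction.
\end{proof}

\begin{prop}\label{prop:core}
For $\delta$ as in Lemma \ref{lem:two-points} and $k\leq n$, the set
$$E(Z)=\left(\widetilde K\cap\mathcal B_\delta(Z)\right)\setminus\bigcup_{i\neq j}P(z_i,z_j)$$
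has volume bounded independently of $Z$.
\end{prop}

\begin{proof}
Choose a finite subset of $\Delta^k$ which is $\delta$-dense for the $\ell^1$-norm. Each $x\in\mathcal B_\delta(Z)$ satisfies $|m_Z(x,a)|\leq3\delta$ for some $a$ in this subset. By Lemma \ref{lem:two-points}, the points of $E(Z)$ that correspond to a given $a$, and lie outside the balls $B(z_i,R)$, form a set of diameter at most $R$. So $E(Z)$ is covered by a bounded number of balls of radius $R$.
\end{proof}

\subsection{Vertex matching}\label{subsec:matching}
The sets of passages can have arbitrarily large volume, so we need $J_Z$ to decay along them. In \cite{CF} and \cite{LW}, smallness of the numerator of the Jacobian comes from an eigenvalue matching theorem. Its place is taken here by the following statement: along the passages of an edge, the field of any third vertex matches that of one of the two endpoints, up to an integrable error.

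\begin{thm}[Vertex matching]\label{thm:matching}
For every $\delta>0$, there exist a $\delta$-admissible family and a constant $C$ such that
$$\int_{P(z,z')}\min\left\{|w_y-w_z|,\,|w_y-w_{z'}|\right\}dx\leq C$$
for all $z,z',y\in X$.
\end{thm}

We prove this in Section \ref{sec:counting}.

\subsection{Proof of Theorem \ref{thm:Jacobian}}\label{subsec:proof-Jacobian}
Take $\delta$ from Lemma \ref{lem:two-points}, and then the family from Theorem \ref{thm:matching}. The number $J_Z(x)$ is $k!$ times the volume of the Euclidean simplex with vertices $w_{z_i}(x)$, all of which have norm at most $2$. Therefore
$$J_Z\leq 4^{k-1}|w_{z_h}-w_{z_i}|\leq 4^k\qquad\text{for all } h\neq i.$$
The integral of $J_Z$ over $E(Z)$ is thus bounded, by Proposition \ref{prop:core}. Given $i\neq j$, the hypothesis $k\geq2$ provides a third index $h$, and
$$J_Z\leq4^{k-1}\min\{|w_{z_h}-w_{z_i}|,\,|w_{z_h}-w_{z_j}|\}.$$
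Theorem \ref{thm:matching} then bounds the integral over $P(z_i,z_j)$. Adding these finitely many bounds proves the theorem. \qed

\section{Reduction to a Counting Problem}\label{sec:counting}

To prove Theorem \ref{thm:matching}, we count how many times two geodesics with a common origin are forced together. We then construct fields whose difference decays exponentially in this count. The strategy of producing exponential decay from coarse contraction is due to Mineyev \cite{Mi}, and also appears in \cite{CRW}. We implement it with Frink's chain construction \cite{Fri}, in the way one builds visual metrics for hyperbolic spaces.

\subsection{Ladders}
For $p,q\in X$ and $s>0$, consider the shadow
$$\Sh_p(q,s)=\{y\in X : [p,y]\cap B(q,s)\neq\emptyset\}.$$

\begin{defn}
A \emph{ladder} of height $N$ at $p$ is a sequence of points $q_1,\ldots,q_N$ with $d(p,q_l)\geq l$ for all $l$, and
$$\Sh_p(q_{l+1},3W)\subseteq\Sh_p(q_l,W)\qquad(1\leq l<N).$$
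We let $(y|y')_p$ be the largest height of a ladder at $p$ with $y,y'\in\Sh_p(q_N,W)$, or zero if there is none.
\end{defn}

This number is at most $d(p,y)+W$. It is symmetric in $y,y'$ and invariant under isometries.

\begin{lem}\label{lem:ladder}
\begin{enumerate}
\item We have $(y|y'')_p\geq\min\{(y|y')_p,(y'|y'')_p\}-1$.
\item Given $r,\delta>0$, there exists $N_0$ such that $(y|y')_p\geq N_0$ implies $|\nabla f_y-\nabla f_{y'}|\leq\delta/2$ on $B(p,r)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), we can assume that the minimum is at least $2$. Let $q$ and $q'$ be the last points of ladders realizing $(y|y')_p$ and $(y'|y'')_p$. The geodesic $c$ from $p=c(0)$ to $y'$ has points $c(t)\in B(q,W)$ and $c(t')\in B(q',W)$. Exchanging $y$ and $y''$ if necessary, we assume $t\leq t'$. The distance from $c$ to $[p,y'']$ is convex, vanishes at $0$, and is at most $2W$ at $t'$. So it is at most $2W$ at $t$, and both $y$ and $y''$ lie in $\Sh_p(q,3W)$. Deleting $q$ from its ladder now gives $(y|y'')_p\geq(y|y')_p-1$.

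For (2), let $q$ be the last point of a ladder realizing $(y|y')_p$, and let $x\in B(p,r)$. Each point of $[p,y]$ is within $r$ of $[x,y]$, and likewise for $y'$. Thus $[x,y]$ and $[x,y']$ both meet $B(q,W+r)$, while $d(x,q)\geq N_0-r$. As $N_0\to\infty$, the angle $\angle_x(y,y')$ tends to zero by (\ref{eqn:angle}), and the lengths of both gradients tend to one, uniformly.
\end{proof}

\begin{lem}\label{lem:Frink}
Fix $p$, and put $\varrho(y,y')=2^{-(y|y')_p/2}$. There is a metric $D$ on the set $X$ such that $\varrho/2\leq D\leq\varrho$ off the diagonal.
\end{lem}

\begin{proof}
For distinct points, let $D$ be the infimum of the sums $S=\sum_{l=1}^m\varrho(y_{l-1},y_l)$ over all chains joining them. It suffices to prove $\varrho(y_0,y_m)\leq2S$, which we do by induction on $m$. Let $l<m$ be the largest index for which the first $l$ terms have sum at most $S/2$. Cut the chain into three parts, from $y_0$ to $y_l$, from $y_l$ to $y_{l+1}$, and from $y_{l+1}$ to $y_m$, omitting any part with no steps. The first and last parts have sums at most $S/2$. By induction, the endpoints of each part satisfy $\varrho\leq S$. At most two applications of Lemma \ref{lem:ladder}(1), each costing a factor $\sqrt2$, finish the proof.
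\end{proof}

\subsection{Construction of the vector fields}
Fix a point $o\in X$, a radius $r$, and a smooth function $\chi\geq0$ supported in $B(o,r)$ with $\sum_{\gamma\in\Gamma}\chi(\gamma^{-1}x)=1$.

\begin{prop}\label{prop:fields}
For every $\delta>0$, there exist a $\delta$-admissible family and a constant $C$ such that, for all $x,y,y'\in X$,
$$|w_y(x)-w_{y'}(x)|\leq C\max_{p\in B(x,r)}2^{-(y|y')_p/2}.$$
\end{prop}

\begin{proof}
The restrictions of the fields $\nabla f_y$ to $B(o,r)$ are bounded and equicontinuous. So there are finitely many points $y_j$ such that the sets
$$V_j=\{y\in X : |\nabla f_y-\nabla f_{y_j}|\leq\delta/2\text{ on }B(o,r)\}$$
cover $X$. Take $N_0$ from Lemma \ref{lem:ladder}(2), and $D$ from Lemma \ref{lem:Frink} with $p=o$. Define
$$b_j(y)=\max\left\{0,\,1-2^{1+N_0/2}D(y,V_j)\right\},\qquad \beta_j=\frac{b_j}{\sum_l b_l}.$$
The denominator is at least one. Hence each $\beta_j$ is Lipschitz for $D$, and
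\begin{equation}\label{eqn:beta}
|\beta_j(y)-\beta_j(y')|\leq C\,2^{-(y|y')_o/2}.
\end{equation}
If $\beta_j(y)>0$, then either $y\in V_j$, or $(y|y')_o\geq N_0$ for some $y'\in V_j$. In both cases $|\nabla f_y-\nabla f_{y_j}|\leq\delta$ on $B(o,r)$. Now set
$$w_z(x)=\sum_{\gamma\in\Gamma}\sum_j\chi(\gamma^{-1}x)\,\beta_j(\gamma^{-1}z)\,\nabla f_{\gamma y_j}(x).$$
This family is equivariant, and $w_z(x)$ is a convex combination of vectors within $\delta$ of $\nabla f_z(x)$. Near any $x$, the sum has a uniformly bounded number of non-zero terms, each with bounded covariant derivative. So the family is $\delta$-admissible. The required estimate follows from (\ref{eqn:beta}), since only elements $\gamma$ with $\gamma o\in B(x,r)$ contribute at $x$.
\end{proof}

\subsection{Angle inequalities}
It remains to find tall ladders. Let $z\neq z'$ and $y$ be points of $X$, and let $c:[0,L]\to X$ be the unit speed geodesic from $z$ to $z'$. For any point $x$, let $c(t(x))$ be its nearest point on $c$. By Lemma \ref{lem:width}, we have $d(x,c(t(x)))\leq W$ for all $x\in P(z,z')$.

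The function $\varphi(t)=d(c(t),y)$ is convex and $1$-Lipschitz, with its minimum at $t(y)$. We call a passage $x\in P(z,z')$ \emph{$T$-regular} if $T<t(x)<L-T$, if $d(x,y)\geq T$, and if the right derivative of $\varphi$ increases by at most $1/T$ on $[t(x)-T,t(x)+T]$.

\begin{lem}\label{lem:angles}
There exists $T\geq 2W+r+1$, independent of $z,z',y$, such that the following holds for every $x\in P(z,z')$.
\begin{enumerate}
\item Let $q\in B(c(t),4W+r)$. If $t\geq t(x)+T$, then $\angle_x(q,z')\leq\epsilon$. If $t\leq t(x)-T$, then $\angle_x(q,z)\leq\epsilon$.
\item Let $x$ be $T$-regular. If $t(x)\leq t(y)$, then $\angle_x(y,z')\leq\epsilon$. If $t(x)\geq t(y)$, then $\angle_x(y,z)\leq\epsilon$.
\end{enumerate}
\end{lem}

\begin{proof}
We show that each part holds for all large $T$. In each part the two assertions have the same proof, and we treat the first.

For (1), convexity shows that $c(t)$ is within $W$ of $[x,z']$. So $q$ is within $5W+r$ of $[x,z']$, whereas $d(x,q)\geq T-5W-r$. Now apply (\ref{eqn:angle}).

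For (2), take a sequence of counterexamples with $T_\nu\to\infty$. After translating by $\Gamma$ and passing to a subsequence, we have $x_\nu\to x\in\widetilde K$ and $y_\nu\to\xi\in\partial X$, and the geodesics $t\mapsto c_\nu(t(x_\nu)+t)$ converge to a line $\ell$. The points $z_\nu,z'_\nu$ converge to $\ell(-\infty),\ell(\infty)$, which therefore subtend an angle at least $\pi-\epsilon$ at $x$. Lemma \ref{lem:width} then applies to long segments of any line parallel to $\ell$, and shows that every such line meets $B(x,W)$. In particular, $\ell$ bounds no flat half-plane.

For each fixed $t$, the derivatives $\varphi_\nu'(t(x_\nu)+t)$ converge to $-\cos\angle_{\ell(t)}(\ell(\infty),\xi)$. By regularity this limit is independent of $t$, so Proposition \ref{prop:sector} forces the angle to be $0$ or $\pi$. Since $t(x_\nu)\leq t(y_\nu)$, the derivatives are non-positive for $t<0$, and the angle is $0$. Thus $\xi=\ell(\infty)$, and $\angle_{x_\nu}(y_\nu,z'_\nu)\to0$. This is a contradiction.
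\end{proof}

\subsection{Proof of Theorem \ref{thm:matching}}
We use the family from Proposition \ref{prop:fields} and the constant $T$ from Lemma \ref{lem:angles}. We can assume $z\neq z'$, as otherwise there are no passages. Note that the integrand is at most $4$.

First consider the passages that are not $T$-regular. Those with $t(x)\leq T$, $t(x)\geq L-T$, or $d(x,y)<T$ lie in the balls of radius $T+W$ around $z,z',y$. To each of the others corresponds an interval $[t(x)-T,t(x)+T]$ on which the right derivative of $\varphi$ increases by more than $1/T$. The total increase is at most $2$, so a maximal disjoint collection of these intervals has at most $2T$ members. These passages are therefore covered by at most $2T$ balls of radius $2T+W$. Hence the irregular passages contribute a bounded amount to the integral.

Next, choose a maximal collection of $T$-regular passages $q_1,\ldots,q_m$ whose parameters $t_l=t(q_l)$ satisfy $t_{l+1}\geq t_l+T$. Let $l_0$ be the number of indices with $t_l\leq t(y)$. By maximality, to each $T$-regular passage $x$ we can assign an index $l$ with $|t(x)-t_l|<T$, and then $x\in B(q_l,T+2W)$.

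Suppose that $l\leq l_0-2$, and let $p\in B(x,r)$. We claim that $q_{l+2},\ldots,q_{l_0}$ is a ladder at $p$. For $i\geq1$ we have $t_{l+1+i}\geq t(x)+iT$, and so
$$d(p,q_{l+1+i})\geq iT-2W-r\geq i.$$
Moreover $p\in B(c(t(x)),W+r)$, so Lemma \ref{lem:angles}(1) gives
\begin{equation}\label{eqn:back}
\angle_{q_j}(p,z)\leq\epsilon\qquad(l+2\leq j\leq l_0).
\end{equation}
Now let $l+2\leq j<l_0$, and suppose a geodesic from $p$ passes through a point $q\in B(q_{j+1},3W)$. Then $q\in B(c(t_{j+1}),4W)$, so $\angle_{q_j}(q,z')\leq\epsilon$ by the same lemma. As $q_j$ is a passage, this and (\ref{eqn:back}) give $\angle_{q_j}(p,q)\geq\pi-3\epsilon$. By Lemma \ref{lem:width}, $[p,q]$ meets $B(q_j,W)$. This proves the claim.

Lemma \ref{lem:angles}(2) gives $\angle_{q_{l_0}}(y,z')\leq\epsilon$. Using (\ref{eqn:back}) and Lemma \ref{lem:width} once more, we see that both $y$ and $z'$ lie in $\Sh_p(q_{l_0},W)$. Consequently
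$$(y|z')_p\geq l_0-l-1.$$
When $l\geq l_0+3$, the same argument with the ladder $q_{l-2},\ldots,q_{l_0+1}$ gives $(y|z)_p\geq l-l_0-2$. We now apply Proposition \ref{prop:fields}, and enlarge the constant to cover the four remaining values of $l$. This yields
$$\min\left\{|w_y(x)-w_z(x)|,\,|w_y(x)-w_{z'}(x)|\right\}\leq C\,2^{-|l-l_0|/2}.$$
The balls $B(q_l,T+2W)$ have uniformly bounded volume, so the integral over the regular passages is bounded by a convergent geometric series. This proves Theorem \ref{thm:matching}. \qed

\section{Bounded classes and simplicial volume}\label{sec:bounded}

We now identify the class of the cochains (\ref{eqn:cochain}) and deduce the {\bf Main Theorem}. We then discuss its limits, and work out the case of an isolated hypersurface.

\subsection{Bounded cohomology}\label{subsec:cohomology}
Identify $\Gamma$ with the orbit $\Gamma o$, and let $C^k(\Gamma)$ be the space of real functions on $\Gamma^{k+1}$, with the simplicial coboundary. The invariant cochains compute $H^*(\Gamma,\mathbb R)\simeq H^*(M,\mathbb R)$. A class with a bounded invariant representative is bounded as a singular class on $M$. The simplicial volume $\|M\|$ is the infimum of the $\ell^1$-norms of real fundamental cycles, and it is positive if and only if the generator of $H^n(M,\mathbb R)$ is bounded \cite{Gr}.

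\begin{lem}\label{lem:class}
For any $\delta$-admissible family with $\delta<1/4$, and any closed form $\alpha$ on $M$ with lift $\widetilde\alpha$, the cochain $I_{\widetilde\alpha}$ is an invariant cocycle representing $[\alpha]$.
\end{lem}

\begin{proof}
The map $I:\Omega^*(X)\to C^*(\Gamma)$ is $\Gamma$-equivariant. The restriction of $s_Z$ to a face of $\Delta^k$ is the map associated to the corresponding subtuple. Since $\tau$ is closed and $s_Z^*\tau$ has compact support, Stokes' theorem shows that $I$ is a chain map. (The sign $(-1)^n$ from moving $d$ past $s_Z^*\tau$ cancels the one in the boundary orientation of $X\times\Delta^k$.)

In degree zero, $I_1(z)=\int_Xw_z^*\tau$. Outside a compact set, the linear homotopy from $w_z$ to $\nabla f_z$ avoids the support of $\tau$. So the integral is the total index of $\nabla f_z$, which is one. Thus $I$ extends the identity of $\mathbb R$.

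Both complexes are resolutions of $\mathbb R$ by $\Gamma$-acyclic modules. For $\Omega^*(X)$, this holds because $X$ is contractible and the action is free and proper. It follows that $I$ induces the canonical isomorphism from the de Rham cohomology of $M$ to $H^*(\Gamma,\mathbb R)$.
\end{proof}

\subsection{Proof of the Main Theorem}
Suppose a class of degree $2\leq k\leq n$ vanishes on a neighborhood $U$ of the compact set $F$. Take a closed form representing it, and a primitive on $U$. Multiply the primitive by a cutoff function that is compactly supported in $U$ and equal to one near $F$. Subtracting its differential, we obtain a representative $\alpha$ whose support $K$ is disjoint from $F$.

Choose $\delta$ and the admissible family by applying Theorem \ref{thm:Jacobian} to $K$. By Proposition \ref{prop:reduction},
$$|I_{\widetilde\alpha}(Z)|\leq C\,\|\alpha\|_\infty\int_{\widetilde K\cap\mathcal B_\delta(Z)}J_Z(x)\,dx\leq C'$$
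for all $Z$. By Lemma \ref{lem:class}, this bounded cocycle represents the given class.

The direct limit of the groups $H^k(U,\mathbb R)$, over neighborhoods $U$ of $F$, is the \v{C}ech cohomology $\check H^k(F,\mathbb R)$. It vanishes for $k>\dim F$, which gives (1). If $F\neq M$, then the generator of $H^n(M,\mathbb R)$ is represented by a form supported in the open set $M\setminus F$. It is therefore bounded, and $\|M\|>0$. Together with Lemma \ref{lem:locus}, this gives (2). \qed

\subsection{Obstructions to a stronger statement}\label{subsec:obstruction}
The condition $k\geq2$ is necessary, since no non-zero class of degree one is bounded. The converse of part (2) fails for a product of two hyperbolic surfaces. More interestingly, for smooth metrics the flat locus cannot be replaced by the union of the complete flats.

\begin{prop}\label{prop:example}
There is a closed non-positively curved $3$-manifold with $\|M\|=0$, such that some point of $X$ lies on no flat plane.
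\end{prop}

\begin{proof}
Start with a hyperbolic pair of pants $\Sigma$ with three very long cuffs of equal length. It is the union of two right-angled hexagons, each close to an ideal triangle, glued along three short seams. Change the warping function in very thin collars, so that $\Sigma$ is a flat cylinder near each cuff and negatively curved elsewhere. By convexity, a geodesic crossing a hexagon from one seam to another stays within a seam length of the cuff between them. So it misses the center $x_0$ of the hexagon, and every geodesic through $x_0$ meets $\partial\Sigma$ transversally.

Let $S^1$ have the length of a cuff, and glue two copies of $\Sigma\times S^1$ along their boundary tori, exchanging the two circle factors. The result is a non-positively curved graph manifold, so $\|M\|=0$ by \cite{So}. A flat plane through a point over $x_0$ must be tangent to the circle factor, and to the horizontal lift of a geodesic through $x_0$. Follow this geodesic into the adjacent piece. The tangent plane of the flat does not contain the new circle direction, and this persists under parallel transport within that piece. Once the geodesic has crossed the flat cylinder, the plane therefore has negative curvature, which is a contradiction.
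\end{proof}

\subsection{The case of an isolated hypersurface}\label{subsec:hypersurface}
Suppose that $M$ contains a closed, embedded, totally geodesic hypersurface, with a lift $H\subset X$ such that every line at bounded distance from $H$ lies in $H$. This is the hypothesis of \cite[Theorem 1.1]{CRW}. We verify that it implies $F\neq M$.

Let $h=d(\cdot,H)$. The stabilizer of $H$ is cocompact on $H$. Taking limits, we see that $h$ is never a positive constant along a ray, and that geodesic segments in $\{1/2\leq h\leq3/2\}$ have bounded length. A convex planar arc has total turning at most $2\pi$, so a very long one contains a long, almost straight subarc. Hence there is a bound $L_0$ on the length of convex arcs that lie both in a flat sector and in $\{h=1\}$.

Consider a flat sector whose vertex $x$ satisfies $h(x)<1$. Along a ray from $x$, either $h$ is non-increasing, or the ray \emph{escapes}, crossing $\{h=1\}$ exactly once. The crossing points form convex arcs. If the sector had rays of both kinds, one of these arcs would be unbounded. So in any fan at $x$, either all rays escape or none does.

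Now let the fan be balanced. If $x\in H$, its directions form a connected set that does not lie on one side of $T_xH$. Some ray is then contained in $H$, so no ray escapes. If $x\notin H$, all rays must escape, as otherwise every edge direction would have negative inner product with $\nabla h$. In that case the crossing arc of a sector of angle at least $\pi/2$ has length at most $L_0$, so the binding reaches $\{h=1\}$ within distance $L_0$ of $x$.

If we had $F=M$, we could take balanced fans at points $x_\nu\notin H$ converging to a point of $H$. As in Lemma \ref{lem:locus}, they would yield a limiting balanced fan with vertex on $H$ and an escaping binding. This is a contradiction.

\section{Concluding remarks}

Proposition \ref{prop:example} leaves open whether quadrants can be improved to half-planes in part (2) of the {\bf Main Theorem}. Fans containing no half-plane enter the proof only through Lemma \ref{lem:two-points}.

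For real analytic metrics, Connell, Ruan and Wang \cite{CRW} expect every closed rank one manifold to have positive simplicial volume. By part (2), this would follow from a purely geometric statement: the complete flats of an analytic rank one manifold do not cover it. We do not know whether that statement holds in all dimensions.

\end{document}
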